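\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\db}{{\overline\partial}}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\mathrm{tr}}

\numberwithin{equation}{section}

\begin{document}

\title[Removable sets for bundles with $L^2$ curvature]{Removable sets
for holomorphic bundles with square integrable curvature}
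\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32D20, 32L05, 53C07}

\keywords{Removable singularity, reflexive sheaf, Hausdorff measure,
Hermite--Einstein metric}


\begin{abstract}
We prove that a hermitian holomorphic vector bundle with square integrable
curvature extends as a reflexive sheaf across every closed set of vanishing
Hausdorff measure in real codimension two. This improves the codimension
four of the Bando--Siu theorem to the optimal one. As an application, the
same sets are removable for hermitian Yang--Mills--Higgs metrics of finite
energy, up to an analytic set of complex codimension at least three.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed subset of a complex manifold $X$ of dimension $n\geq 2$,
and let $E$ be a hermitian holomorphic vector bundle on $X\setminus S$ with
square integrable curvature. Bando \cite{Ba} showed that $E$ extends across
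$S$ when $S$ is a point of a surface. Bando and Siu \cite[Theorem 2]{BS}
showed that $E$ extends as a reflexive sheaf whenever the Hausdorff measure
$\cH^{2n-4}$ is locally finite on $S$. Their theorem is the standard way to
turn limits of connections into coherent sheaves; see \cite{JZ} for a recent
instance. It leaves open how large $S$ may be.

The results for larger sets that are known to us require $S$ to have a
special shape. There are theorems of Thullen type, in which $S$ is a part of
a complex hypersurface \cite{She1,Siu2,DI}. Along a smooth submanifold of
real codimension two, a connection with suitably integrable curvature has a
limit holonomy, which is the obstruction to extending it \cite{SS,She2}. For
general closed sets, the removable singularity theorems for Yang--Mills
fields in \cite{TT,SU} again assume real codimension four.

We determine the critical dimension. Theorem \ref{main} says that $E$ extends
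as a reflexive sheaf whenever $\cH^{2n-2}(S)=0$. This is the condition under
which Shiffman \cite{Sh1} extended holomorphic functions. The theorem also
covers purely unrectifiable sets of $\sigma$--finite $\cH^{2n-2}$--measure.
No equation, sign condition or smallness condition is imposed on the
curvature. The result is optimal in the scale of Hausdorff measures: a set of
locally finite $\cH^{2n-2}$--measure need not be removable, even for flat
line bundles (Proposition \ref{sharp}).

The proof rests on the fact that almost every real $2$--plane misses $S$. On
a surface this allows us to rebuild the connection from its holonomy along a
fine grid. In higher dimensions the extensions on two--dimensional slices are
assembled into a coherent sheaf. The Hartogs theorem for sheaves of
\cite{Siu1} does not apply here, because $S$ may meet every small
three--sphere around a given point.

Finally, we show that a solution of the hermitian Yang--Mills--Higgs equation
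of finite energy on $X\setminus S$ is smooth wherever the extended sheaf is
locally free (Theorem \ref{reg}).

\section{Transparent sets and metrics of finite energy}

Throughout, $X$ is a complex manifold of dimension $n\geq 2$, and $S\subset
X$ is a closed subset. Bundles and metrics on $X\setminus S$ are of class
$C^\infty$. We write $r$ for the rank of the bundle, $\DD$ for the unit disc,
and $m=n-1$.

\begin{definition}
A unitary connection over $X\setminus S$ with curvature $F$ has
\textit{finite energy} if $\int_{K\setminus S}|F|^2<\infty$ for every compact
set $K\subset X$. A hermitian holomorphic vector bundle has finite energy if
its Chern connection does.
\end{definition}

\begin{definition}
A closed subset $S$ of an open set $U\subset\CC^n$ is \textit{transparent} if
it has the following three properties:
\begin{itemize}
\item[$\mathbf{T_1}$:] $\cH^{2n-1}(S)=0$;
\item[$\mathbf{T_2}$:] almost every complex affine line misses $S$;
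\item[$\mathbf{T_3}$:] almost every real affine $2$--plane misses $S$.
\end{itemize}
A closed subset of $X$ is transparent if it is so in some holomorphic chart
around each point.
\end{definition}

The lines or planes that meet $S$ form a $\sigma$--compact set. By Fubini's
theorem, $\mathbf{T_2}$ and $\mathbf{T_3}$ therefore say that the projection
of $S$ along almost every direction of the given kind is a Lebesgue null set.

\begin{lemma}\label{examples}
If $\cH^{2n-2}(S)=0$, then $S$ is transparent. More generally, $S$ is
transparent if it is purely $(2n-2)$--unrectifiable and has $\sigma$--finite
$\cH^{2n-2}$--measure.
\end{lemma}

\begin{proof}
We work in a chart. Property $\mathbf{T_1}$ is clear. If $\cH^{2n-2}(S)=0$,
then every linear image of $S$ in $\RR^{2n-2}$ is a null set. This proves the
first assertion.

For the second one it suffices to treat a purely unrectifiable Borel set of
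finite $\cH^{2n-2}$--measure. Then $\mathbf{T_3}$ is the
Besicovitch--Federer projection theorem \cite[Theorem 18.1]{Ma}. By
\cite[Theorem 1.2]{HJJL}, such a set also has null image under almost every
member of any transversal family of maps $\pi_\lambda$ to $\RR^{2n-2}$. For
linear maps that depend affinely on $\lambda$, transversality means that
$\lambda\mapsto\pi_\lambda(x)$ is a submersion, uniformly for all unit
vectors $x$ with $|\pi_\lambda(x)|$ sufficiently small. Take
$\pi_\lambda(w,z)=w-z\lambda$ on $\CC^m\times\CC$, with $\lambda$ in a
bounded open subset of $\CC^m$. If $(w,z)$ is a unit vector and
$|w-z\lambda|$ is small, then $|z|$ is bounded below, and the derivative in
$\lambda$ is $-z\cdot\Id$. This gives $\mathbf{T_2}$.
\end{proof}

In the next four lemmas $S$ is a transparent subset of an open set
$U\subset\CC^n$.

\begin{lemma}\label{box}
Let $x_0\in U$. For almost every basis $e_1,\ldots,e_n$ of $\CC^n$, the
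corresponding affine coordinates $(w_1,\ldots,w_m,z)$ centered at $x_0$ can
be rescaled so that the following holds for some $R>1$. The closure of
$$
\Omega=\DD^m\times\{|z|<R\}
$$
lies in $U$, we have $|z|<1$ on $S\cap\overline\Omega$, and the projection
$N$ of $S\cap\Omega$ to $\DD^m$ is a closed null set.
\end{lemma}

\begin{proof}
Apply Eilenberg's inequality \cite[2.10.25]{Fe} to the projection
$U\setminus\{x_0\}\to\PP^{n-1}$. By $\mathbf{T_1}$, for almost every $e_n$
the line $x_0+\CC e_n$ meets $S$ in a set of length zero. So this line
contains arbitrarily small circles around $x_0$ that miss $S$. Rescale $z$
so that one of them is $|z|=1$. A neighborhood of this circle misses $S$,
which gives the first two assertions after rescaling $w$. The projection is
proper on $S\cap\Omega$, so $N$ is closed. By $\mathbf{T_2}$ it is a null set
for almost every $e_n$.
\end{proof}

The following argument is that of \cite{Sh1}.

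\begin{lemma}\label{hartogs}
Sections of a reflexive coherent sheaf on $U$ extend uniquely across $S$.
\end{lemma}

\begin{proof}
Let $f$ be holomorphic on $\Omega\setminus S$. Its Cauchy integral over the
circles $|z|=(1+R)/2$ is holomorphic, and it agrees with $f$ inside these
circles for $w\notin N$. Since $N$ is nowhere dense, it extends $f$. A
reflexive sheaf is locally the kernel of a homomorphism between free sheaves,
so the general case follows.
\end{proof}

\begin{lemma}\label{slices}
Let $(E,h)$ be a hermitian holomorphic vector bundle of finite energy on
$U\setminus S$. For almost every complex affine $2$--plane $P$, the set
$S\cap P$ is transparent in $U\cap P$, and the restriction of $(E,h)$ to
$(U\cap P)\setminus S$ has finite energy.
\end{lemma}

\begin{proof}
The energy is finite by Fubini's theorem, and $\cH^3(S\cap P)=0$ by
Eilenberg's inequality. Consider the manifold of pairs $L\subset P$, where
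$L$ is a complex affine line, or alternatively a real affine $2$--plane that
is not a complex line. In both cases the complex affine group acts
transitively on the pairs, so $(L,P)\mapsto L$ is a submersion. Hence the
pairs for which $L$ meets $S$ form a null set. Fubini's theorem for
$(L,P)\mapsto P$ now gives $\mathbf{T_2}$ and $\mathbf{T_3}$ in almost every
$P$.
\end{proof}

\begin{lemma}\label{cap}
For every compact set $K\subset S$ there are functions $\psi_k\in
C_c^\infty(U)$ with $0\leq\psi_k\leq 1$, equal to $1$ near $K$, that tend to
zero in $W^{1,2}$ and almost everywhere.
\end{lemma}

\begin{proof}
The assertion is that $K$ has Newtonian capacity zero. Otherwise $K$ carries
a probability measure $\mu$ with $\iint|x-y|^{2-2n}d\mu\,d\mu<\infty$. The
projection of such a measure to almost every real subspace of dimension
$2n-2$ is absolutely continuous \cite[Theorem 9.7]{Ma}. This contradicts
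$\mathbf{T_3}$.
\end{proof}

\section{Extension theorem for bundles of finite energy}

Our main result is as follows.

\begin{theorem}\label{main}
Let $X$ be a complex manifold of dimension $n\geq 2$, and let $S\subset X$ be
a closed subset with $\cH^{2n-2}(S)=0$ or, more generally, a transparent
closed subset. Let $(E,h)$ be a hermitian holomorphic vector bundle of finite
energy on $X\setminus S$. Then $E$ extends uniquely to a reflexive coherent
sheaf $\cE$ on $X$. If $n=2$, then $\cE$ is locally free.
\end{theorem}

By Lemma \ref{hartogs}, a reflexive extension must be the direct image of $E$
under the inclusion of $X\setminus S$ in $X$. So uniqueness holds, and
existence is a local question. We treat surfaces in this section and higher
dimensions in the next one. First we show that the dimension $2n-2$ is
critical.

\begin{proposition}\label{sharp}
Let $S=\{(w,z)\in\CC^m\times\CC: w_1=|z|^2\}$, a real analytic submanifold of
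dimension $2n-2$. There is a flat hermitian line bundle on $\CC^n\setminus S$
with no coherent extension to a neighborhood of the origin.
\end{proposition}

\begin{proof}
Let $E$ be the pull--back, under $w_1-|z|^2$, of the flat line bundle on
$\CC^*$ with holonomy $-1$. Suppose that $E$ extends. The double dual of the
extension is a line bundle. So $E$ has a nowhere vanishing holomorphic
section $\sigma$ on $V\setminus S$, where $V=\{|w_j|<\delta^2,\
|z|<2\delta\}$ and $\delta$ is small. As $E^{\otimes 2}$ is trivial as a flat
bundle, $f=\sigma^2$ is a nowhere vanishing holomorphic function.

We have $|z|<\delta$ on $S\cap V$, and the discs $w=\mathrm{const}$ with
$w_1\notin\RR$ miss $S$. As in Lemma \ref{hartogs}, both $f$ and $1/f$ extend
to $V$. Hence $f=q^2$ with $q$ holomorphic on $V$. The section $\sigma/q$ has
square $1$, so it is parallel. But the holonomy along the circle
$|w_1|=\delta^2/2$ in the $w_1$--axis is $-1$, a contradiction.
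\end{proof}

We now construct a Sobolev gauge across $S$ in real dimension four. The
selection of a grid by averaging goes back to Federer and Fleming, and was
used for connections by Petrache and Rivi\`ere \cite{PeR}. Bundles were built
from lattice holonomies by L\"uscher \cite{Lu}. We do this by means of almost
projections, as in the theory of almost flat bundles \cite{CGM}. We write
$B_\rho$ for the ball of radius $\rho$ around the origin, and $B=B_1$.

\begin{proposition}\label{gauge}
Let $S$ be a transparent subset of a neighborhood $U$ of $0\in\CC^2$. Let
$\nabla$ be a unitary connection of finite energy on a bundle $E$ over
$U\setminus S$, and let $\epsilon>0$. After a dilation of the coordinates,
there are a form $A\in W^{1,2}(B,\Lambda^1\otimes\mathfrak u(r))$ with
$\|A\|_{L^4}\leq\epsilon$ and a unitary trivialization $\Phi:E\to\CC^r$ over
$B\setminus S$, of class $W^{2,2}_{\mathrm{loc}}$, such that
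$$
\Phi\circ\nabla\circ\Phi^{-1}=d+A\, .
$$
\end{proposition}

\begin{proof}
By $\mathbf{T_3}$ there are real linear coordinates on $\CC^2$ such that
almost every translate of each of the six coordinate $2$--planes misses $S$.
The constants $C$ below depend only on these coordinates and on $r$. The
energy is invariant under dilations. So we may assume that
$\overline{B_2}\subset U$ and that $e=\int_{B_2\setminus S}|F|^2$ is as small
as we wish.

\textit{Step 1: The grid.} For small $\delta>0$ and $t\in[0,\delta)^4$,
consider the cubical grid with vertices $t+\delta\ZZ^4$. For almost every $t$
its $2$--skeleton misses $S$. For a $2$--face $Q\subset B_2$ put
$b(Q)=\int_Q|F|$. Then $b(Q)^2\leq C\delta^2\int_Q|F|^2$, and the mean over
$t$ of $\sum_Q\int_Q|F|^2$ is at most $C\delta^{-2}e$. We can therefore fix
$t$ such that the $2$--skeleton misses $S$ and $\sum_Qb(Q)^2\leq Ce$.

By a cell we mean a closed $4$--cube of the grid that meets $B_{3/2}$. For a
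cell $c$, let $\beta_c$ be the sum of the numbers $b(Q)$ over its $2$--faces.
Then
\begin{equation}\label{beta}
\sum_c\beta_c^2\leq Ce\, .
\end{equation}
In particular every $\beta_c$ is small.

For any two vertices $v,v'$ of a common cell, choose a shortest edge path
between them, the same one for both orders. It lies in every cell that
contains $v$ and $v'$. Let $T_{vv'}:E_{v'}\to E_v$ be the parallel transport
along it. Thus $T_{vv}=\Id$ and $T_{v'v}=T_{vv'}^*$.

The connection is smooth along each face $Q$, so its holonomy around
$\partial Q$ differs from the identity by at most $Cb(Q)$. Given a cell $c$,
choose unitary frames at its vertices that are parallel along a spanning tree
of its edges. The $2$--skeleton of a cube is simply connected. Hence every
edge loop of bounded length in $c$ is a product of a bounded number of
conjugates of boundaries of faces. In these frames we therefore have
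\begin{equation}\label{link}
|T_{vv'}-\Id|\leq C\beta_c\qquad\text{for all vertices }v,v'\text{ of }c\, .
\end{equation}

\textit{Step 2: A smooth bundle on the whole ball.} Fix a real function
$\chi\in C_c^\infty((-1,1)^4)$ with $\sum_{k\in\ZZ^4}\chi(x-k)^2=1$, and put
$\chi_v(x)=\chi((x-v)/\delta)$. Let $V=\bigoplus_vE_v$ be the orthogonal sum
over the vertices of all cells. For $x\in B_{3/2}$ define a hermitian
endomorphism of $V$ by the block matrix
$$
p(x)=\big(\chi_v(x)\chi_{v'}(x)\,T_{vv'}\big)_{v,v'}\, .
$$
On a cell $c$ only the sixteen vertices of $c$ contribute. Using the frames
in \eqref{link}, define on $c$ the isometry $J_0=(\chi_v\Id)_v:\CC^r\to V$
and the orthogonal projection $p_0=J_0J_0^*$. Then $|dp_0|\leq C/\delta$ and
$$
|p-p_0|+\delta|d(p-p_0)|\leq C\beta_c\, .
$$
For small $e$, the spectral projection
$$
\Pi=\frac1{2\pi\ii}\oint_{|\zeta-1|=1/2}(\zeta-p)^{-1}d\zeta
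$$
is therefore smooth of rank $r$ on $B_{3/2}$. By the resolvent identity,
\begin{equation}\label{proj}
|\Pi-p_0|+\delta|d(\Pi-p_0)|\leq C\beta_c\qquad\text{on }c\, .
\end{equation}
Let $E_\delta$ be the image of $\Pi$, with the unitary connection
$\nabla_\delta=\Pi\circ d$. Its curvature is $F_\delta=\Pi\,d\Pi\wedge d\Pi$.
Since $J_0^*dJ_0=\sum_v\chi_vd\chi_v=0$, the corresponding connection on the
image of $p_0$ is flat. So \eqref{proj} gives $|F_\delta|\leq
C\beta_c\delta^{-2}$ on $c$. By \eqref{beta},
\begin{equation}\label{energy}
\int_B|F_\delta|^2\leq Ce\, .
\end{equation}

\textit{Step 3: Comparison with $E$.} Let $K\subset B\setminus S$ be compact.
For small $\delta$ the cells near $K$ miss $S$. Define $J:E\to V$ near $K$ by
$J(x)=(\chi_v(x)T_{vx})_v$, where $T_{vx}$ is the parallel transport along
the segment from $x$ to $v$. Put $\Psi_\delta=\Pi J:E\to E_\delta$.

On a cell near $K$ we use the radial gauge centered at one of its vertices,
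and we define $J_0$ and $p_0$ by this frame. With constants depending on $K$,
the connection form is $O(\delta)$ and its first derivatives are $O(1)$.
Hence $T_{vv'}$ and $T_{vx}$ are $\Id+O(\delta^2)$, and
$d_xT_{vx}=O(\delta)$. As in Step 2, it follows that $J-J_0$ and $\Pi-p_0$
are $O(\delta^2)$, with derivatives $O(\delta)$. Since $p_0J_0=J_0$ and
$p_0\,dJ_0=0$, we obtain
\begin{equation}\label{compare}
\Psi_\delta^*\Psi_\delta=\Id+O(\delta^2),\qquad
\nabla_\delta\circ\Psi_\delta-\Psi_\delta\circ\nabla=O(\delta)
\qquad\text{on }K\, .
\end{equation}

\textit{Step 4: The limit.} We use Uhlenbeck's theorem \cite[Theorem
1.3]{U}: a smooth unitary connection on $\overline B$ of sufficiently small
energy takes the form $d+A$ in some unitary frame of class $W^{2,2}$, with
$\|A\|_{W^{1,2}}\leq C\|F\|_{L^2}$. By \eqref{energy} it applies to
$\nabla_\delta$ and gives forms $A_\delta$ with $\|A_\delta\|_{W^{1,2}}\leq
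C\sqrt e$. In these frames $\Psi_\delta$ becomes a homomorphism
$\Phi_\delta:E\to\CC^r$. Denoting also by $\nabla$ the induced connection on
$\mathrm{Hom}(E,\CC^r)$, we can write \eqref{compare} as
$$
\Phi_\delta^*\Phi_\delta=\Id+O(\delta^2),\qquad
\nabla\Phi_\delta=-A_\delta\Phi_\delta+O(\delta)\, .
$$
So the $\Phi_\delta$ are bounded in $L^\infty\cap W^{1,4}$ on compact subsets
of $B\setminus S$. Along a sequence $\delta\to0$, the $A_\delta$ converge
weakly in $W^{1,2}(B)$ to a form $A$. The $\Phi_\delta$ converge to some
$\Phi$, weakly in $W^{1,4}_{\mathrm{loc}}$ and strongly in
$L^4_{\mathrm{loc}}$ on $B\setminus S$. The limit $\Phi$ is unitary and
satisfies $\nabla\Phi=-A\Phi$. This is the asserted identity, and it shows
that $\Phi\in W^{2,2}_{\mathrm{loc}}$. Finally, $\|A\|_{L^4}\leq C\sqrt
e\leq\epsilon$.
\end{proof}

Next we need the integrability of $W^{1,2}$ connections on surfaces. This is
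known; see \cite{PaR}. We include a proof of the local form that we use. It
combines Gaussian weights, as in H\"ormander's method, with an iteration.

\begin{lemma}\label{dolbeault}
There are constants $\epsilon_0,\rho,C>0$, depending only on $r$, with the
following property. Let $\alpha\in
W^{1,2}(B,\Lambda^{0,1}\otimes\mathfrak{gl}_r(\CC))$ satisfy
$$
\db\alpha+\alpha\wedge\alpha=0,\qquad\|\alpha\|_{L^4}\leq\epsilon_0\, ,
$$
and put $\db_\alpha=\db+\alpha$. Then for every $f\in
L^2(B,\Lambda^{0,1}\otimes\CC^r)$ with $\db_\alpha f=0$, the equation
$\db_\alpha u=f$ has a solution on $B_\rho$ with
$\|u\|_{W^{1,2}(B_\rho)}\leq C\|f\|_{L^2(B)}$.
\end{lemma}

\begin{proof}
For $\kappa\geq1$ let $\|\cdot\|_\kappa$ be the $L^2$ norm on $\CC^2$ with
weight $e^{-\kappa|z|^2}$, and let $\|\cdot\|_{\kappa,B}$ be the same norm
taken over $B$. No constant $C$ will depend on $\kappa$. The operators
$D_j=\partial/\partial\bar z_j$ have the formal adjoints
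$D_j^*=-\partial/\partial z_j+\kappa\bar z_j$, and
$[D_j,D_k^*]=\kappa\delta_{jk}$. For polynomials $u$ in $z,\bar z$ we thus
have
$\|D_j^*u\|_\kappa^2=\|D_ju\|_\kappa^2+\kappa\|u\|_\kappa^2$. Put
$$
[u]_\kappa^2=\kappa\|u\|_\kappa^2+\|D_1u\|_\kappa^2+\|D_2u\|_\kappa^2\, .
$$
The operators $D_j$ and $-D_j^*$ are the components of a connection that is
unitary for the weight. So the inequalities of Kato and Sobolev give
\begin{equation}\label{sob}
\|u\,e^{-\kappa|z|^2/2}\|_{L^4}\leq C[u]_\kappa\, .
\end{equation}

We write $(0,1)$--forms as pairs $\gamma=(\gamma_1,\gamma_2)$. Then
$\db\gamma=D_1\gamma_2-D_2\gamma_1$, and the formal adjoint of this operator
is $\vartheta v=(-D_2^*v,D_1^*v)$. The operator
$\Box=D_1^*D_1+D_2^*D_2+\kappa$ satisfies $\Box\geq\kappa$ and does not raise
degrees, so it is bijective on polynomials. For a polynomial form $\gamma$
put
$$
\psi_j=\Box^{-1}\gamma_j,\qquad u=D_1^*\psi_1+D_2^*\psi_2,\qquad
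v=D_1\psi_2-D_2\psi_1\, .
$$
The commutation relations give $\gamma=\db u+\vartheta v$. The two summands
are orthogonal, and
$\|u\|_\kappa^2+\|v\|_\kappa^2=\langle\gamma,\psi\rangle_\kappa\leq
\kappa^{-1}\|\gamma\|_\kappa^2$. Hence
$[u]_\kappa^2+[v]_\kappa^2\leq2\|\gamma\|_\kappa^2$. Polynomials are dense,
so the linear map $\gamma\mapsto(u,v)$ extends to all $\gamma$ of finite
norm, with the same properties.

Extend $\alpha$ and $f$ by zero. By \eqref{sob}, the operator
$\gamma\mapsto\alpha u$ has norm at most $C\epsilon_0$. For small
$\epsilon_0$ we can therefore solve $\gamma+\alpha u=f$. This yields
\begin{equation}\label{decomp}
f=\db_\alpha u+\vartheta v,\qquad
[u]_\kappa+[v]_\kappa\leq C\|f\|_{\kappa,B}\, .
\end{equation}
Put $f'=\vartheta v$, so that $\|f'\|_{\kappa,B}\leq C\|f\|_{\kappa,B}$. On
$B$ both $u$ and $\alpha$ lie in $W^{1,2}\subset L^4$. So the product rule
gives $\db_\alpha\db_\alpha u=0$ there, and hence $\db f'=-\alpha\wedge f'$
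on $B$. Test this equation with $\eta^2v$, where $\eta\in C_c^\infty(B)$
equals $1$ on $B_{1/2}$. By \eqref{sob} we get
$$
\|\eta f'\|_\kappa^2\leq
C\|\eta f'\|_\kappa\big(\|v\|_\kappa+\epsilon_0[v]_\kappa\big)\, ,
$$
so $\|\eta f'\|_\kappa\leq C(\kappa^{-1/2}+\epsilon_0)\|f\|_{\kappa,B}$.
Splitting $B$ into $B_{1/2}$ and its complement, we find for every $M>0$ that
$$
\|f'\|_{\kappa+M,B}\leq
C\big(\kappa^{-1/2}+\epsilon_0+e^{-M/8}\big)\|f\|_{\kappa,B}\, .
$$

Fix $M\geq1$ and $\epsilon_0$ such that the factor on the right is at most
$1/4$ for all $\kappa\geq M$. Starting from $f_0=f$, repeat the construction
with $\kappa_k=(k+1)M$. This gives $f_{k+1}=f_k-\db_\alpha u_k$ on $B$, with
$$
\|f_k\|_{\kappa_k,B}+[u_k]_{\kappa_k}\leq C4^{-k}\|f\|_{L^2(B)}\, .
$$
Choose $\rho<1$ with $e^{M\rho^2/2}\leq2$. Then $f_k\to0$ in $L^2(B_\rho)$,
and
$$
\|u_k\|_{W^{1,2}(B_\rho)}\leq C\kappa_k2^{-k}\|f\|_{L^2(B)}\, .
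$$
The sum of the $u_k$ is the required solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $n=2$]
Apply Proposition \ref{gauge} to the Chern connection near a given point,
with a small $\epsilon$, and put $\alpha=A^{0,1}$. The curvature of $d+A$
equals $\Phi F\Phi^{-1}$ almost everywhere on $B\setminus S$, and $S$ is a
null set. So $\db\alpha+\alpha\wedge\alpha=0$ on $B$.

In particular, the columns of $\alpha$ are $\db_\alpha$--closed. Lemma
\ref{dolbeault} gives a matrix $G=\Id-u$ on $B_\rho$ with $\db G+\alpha G=0$
and $\|G-\Id\|_{W^{1,2}}\leq C\epsilon$. Applied to $-\alpha^t$, it gives,
after transposing, a matrix $G'$ with $\db G'-G'\alpha=0$ and the same
estimate. The product $G'G$ is holomorphic on $B_\rho$, and
$\|G'G-\Id\|_{L^1}\leq C\epsilon$. For small $\epsilon$ it is therefore
invertible on $B_{\rho/2}$.

On $B_{\rho/2}\setminus S$ the homomorphisms $\Phi^{-1}G:\cO^r\to E$ and
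$G'\Phi:E\to\cO^r$ are weakly holomorphic, hence holomorphic. Their
composition $G'G$ is invertible. So $E$ is holomorphically trivial on
$B_{\rho/2}\setminus S$, and it extends as a vector bundle.
\end{proof}

\section{Extension from two--dimensional slices}

In view of Lemma \ref{slices} and the case of surfaces, the next proposition
completes the proof of Theorem \ref{main}. It involves no metric.

\begin{proposition}\label{assemble}
Let $S$ be a transparent subset of an open set $U\subset\CC^n$, where
$n\geq3$, and let $E$ be a holomorphic vector bundle on $U\setminus S$.
Suppose that for almost every complex affine $2$--plane $P$ the restriction
of $E$ to $(U\cap P)\setminus S$ extends to a holomorphic vector bundle on
$U\cap P$. Then $E$ extends to a reflexive coherent sheaf on $U$.
\end{proposition}

We will use the following theorem of Shiffman \cite[Corollary 2]{Sh2}. Let
$f$ be a measurable function on a polydisc. Suppose that, in each coordinate
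direction, the restriction of $f$ to almost every disc agrees almost
everywhere with a meromorphic function. Then $f$ agrees almost everywhere
with a meromorphic function. Separate meromorphy is used in a similar way for
weakly holomorphic subbundles in \cite{UY,Po}. For standard facts about
coherent sheaves we refer to \cite{GR}.

\begin{proof}
The question is local. Choose coordinates as in Lemma \ref{box}, such that
for each $j\leq m$ the hypothesis holds for almost every plane parallel to
$\CC e_j+\CC e_n$. The letter $L$ will denote a disc in $\DD^m$ obtained by
fixing all coordinates but one. The phrase ``almost every $L$'' refers to
each of the $m$ directions. For almost every $L$, the set $N\cap L$ is null
in $L$, and $E$ extends over $L\times\{|z|<R\}$.

Put $Y=\DD^m\times\PP^1$. From now on $S$ stands for $S\cap\Omega$, which is
closed in $Y$. We will need the following observation.
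\begin{itemize}
\item[$(*)$] An analytic subset of an open subset of $Y$ that misses
$L\times\PP^1$ for almost every $L$ has codimension at least two.
\end{itemize}
Indeed, at a regular point a hypersurface is transversal to one of the $n$
coordinate directions. It then meets all nearby discs in that direction, and
so it meets an open set of slices $L\times\PP^1$.

\textit{Step 1: A distinguished frame.} By the Oka--Grauert principle, $E$
has a holomorphic frame $\tau$ over $\DD^m\times\{1<|z|<R\}$, since this is a
Stein manifold with the homotopy type of a circle. Fix $w^0\notin N$. After
multiplying $\tau$ by a matrix that depends only on $z$, we may assume that
$\tau(w^0,\cdot)$ extends to a frame on $\{w^0\}\times\{|z|<R\}$. Let
$D=\{|z|>1\}\cup\{\infty\}$. We extend $E$ to $Y\setminus S$ by declaring
$\tau$ to be a frame over $\DD^m\times D$. In the same way we get, for almost
every $L$, a vector bundle $E_L$ on $L\times\PP^1$ that agrees with $E$
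outside $S$.

Let $W$ be the set of all $w\in\DD^m\setminus N$ such that $E$ is trivial on
$\{w\}\times\PP^1$. It contains $w^0$. A bundle on $\PP^1$ is trivial if and
only if it has degree zero and its twist by $\cO(-1)$ has no nonzero section.
By semicontinuity and base change, $W$ is open, and $E$ has a unique
holomorphic frame $s$ over $W\times\PP^1$ that equals $\tau$ along
$z=\infty$.

For the same reason, $E_L$ is trivial either on no fiber or on all fibers
outside a discrete subset of $L$. So, for almost every $L$, the set $W\cap L$
is empty or has full measure in $L$. The distributional derivatives of the
characteristic function of $W$ therefore vanish. As $W$ is open and nonempty,
it has full measure in $\DD^m$. Consequently, $W\cap L$ has full measure in
$L$ for almost every $L$.

For such an $L$, the direct image of $E_L$ on the disc $L$ is torsionfree,
hence free of rank $r$. A basis of it gives a frame of $E_L$ along every
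trivial fiber. Normalizing this basis along $z=\infty$, we get a meromorphic
frame $s_L$ of $E_L$ that equals $s$ over $W\cap L$. The poles of $s_L$ and
of its dual frame lie on a discrete set of fibers.

\textit{Step 2: The frame is meromorphic.} Take a small coordinate polydisc
in $Y\setminus S$ on which $E$ is trivial. The entries of $s$ are holomorphic
on an open subset of full measure, so they are measurable. They are
holomorphic on almost every disc in the direction of $z$. On almost every
disc in the direction of $w_j$, they agree almost everywhere with the entries
of $s_L$. By Shiffman's theorem, $s$ extends to a meromorphic frame of $E$ on
$Y\setminus S$.

Write $s=\tau b$ on $\DD^m\times D$, with a meromorphic matrix $b$. The polar
hypersurfaces of $b$ and $b^{-1}$ project into the null set $\DD^m\setminus
W$. So they are tangent to the fibers at all their regular points, and hence
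are pulled back from $\DD^m$. Every divisor on $\DD^m$ is principal.
Therefore there is a holomorphic function $g\not\equiv0$ on $\DD^m$ such that
$$
a=gb\qquad\text{and}\qquad gb^{-1}
$$
are holomorphic on $\DD^m\times D$. We discard the discs $L$ on which $g$
vanishes identically.

From $(*)$ we obtain the following criterion. Let $\sigma$ be a meromorphic
section of $E$, or of its dual, on an open subset of $Y\setminus S$, and
suppose that $\sigma$ is holomorphic over $W$.
\begin{itemize}
\item[$(**)$] If, for almost every $L$, the restriction of $\sigma$ over
$W\cap L$ extends holomorphically over $L$, then $\sigma$ is holomorphic.
\end{itemize}
Indeed, an entry of $\sigma$ tends to infinity at each of its poles outside
its indeterminacy set. Since $W\cap L$ is dense in $L$, these poles miss
almost every slice. They form a hypersurface in the complement of the
indeterminacy set, so by $(*)$ there are none.

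\textit{Step 3: An embedding.} Let $\iota:E\to\cO^r$ send a section to $g$
times its coordinate vector in the frame $s$. Define $\iota_L:E_L\to\cO^r$ in
the same way, using $s_L$. The polar set of $\iota_L$ is a union of fibers,
while over $L\times D$ the matrix of $\iota_L$ is $gb^{-1}$. So $\iota_L$ is
holomorphic on $L\times\PP^1$. By $(**)$, $\iota$ is holomorphic on
$Y\setminus S$. Both are injective homomorphisms of sheaves. Their
meromorphic inverses are $p\mapsto sp/g$ and $p\mapsto s_Lp/g$. Over $D$,
both inverses are given by
\begin{equation}\label{inverse}
p\longmapsto\tau\,ap/g^2\, .
\end{equation}

\textit{Step 4: Polynomial sections.} Let $\cP_k$ be the free sheaf on
$\DD^m$ of polynomials in $z$ of degree at most $k$ with coefficients in
$\cO^r$. For $p\in\cP_k$, expand the entries of $ap$ in Laurent series on
$1<|z|<\infty$. The coefficients define countably many $\cO$--linear forms
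$\lambda_\nu:\cP_k\to\cO$. Let $V=(\frac12\DD)^m$. By the Noether property of
coherent sheaves, finitely many of these forms, say
$\lambda_1,\ldots,\lambda_l$, generate the same subsheaf of $\cP_k^\vee$ over
$V$ as all of them. Over $V$ we set
$$
\Lambda_k=(\lambda_1,\ldots,\lambda_l):
\cP_k\longrightarrow(\cO/g^2\cO)^l,\qquad\cM_k=\ker\Lambda_k\, .
$$
The sheaf $\cM_k$ is coherent.

Let $p$ be a section of $\cP_k|_L$ over an open set $L'\subset L\cap V$. The
polar set of $\iota_L^{-1}p$ in $L'\times\CC$ is a union of fibers. So
$\iota_L^{-1}p$ is holomorphic if and only if it is holomorphic for
$1<|z|<\infty$. By \eqref{inverse}, this happens if and only if every
$\lambda_\nu(p)$ is divisible by $g^2|_L$. Thus
\begin{equation}\label{criterion}
\iota_L^{-1}p\ \text{ is holomorphic on }L'\times\CC
\quad\Longleftrightarrow\quad p\in\ker(\Lambda_k|_L)\, .
\end{equation}

By the theorem of Frisch \cite{Fr}, the points where a coherent sheaf on $V$
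fails to be flat over a coordinate projection have an image of measure zero.
We apply this to the cokernels of all the $\Lambda_k$. For almost every $L$
we get $\mathrm{Tor}_1(\mathrm{coker}\,\Lambda_k,\cO_L)=0$ for all $k$. Hence
\begin{equation}\label{onto}
\cM_k|_L\longrightarrow\ker(\Lambda_k|_L)\quad
\text{is surjective for all }k\, .
\end{equation}

\textit{Step 5: The extension.} On $\Omega'=V\times\{|z|<R\}$, let
$\cG\subset\cO^r$ be the subsheaf generated by all the spaces $H^0(V,\cM_k)$.
It is coherent, again by the Noether property. For $p\in H^0(V,\cM_k)$, the
section $\iota^{-1}p$ is holomorphic on $\Omega'\setminus S$, by
\eqref{criterion} and $(**)$. So $\cG\subset\iota(E)$ on $\Omega'\setminus
S$.

Now let $L$ be a disc for which all of the above holds, and let $x=(w,z)$ be
a point of $\Omega'\setminus S$ with $w\in L$. By the relative Theorem A of
Grauert and Remmert, for large $k$ the fiber of $E_L$ at $x$ is spanned by
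sections that are defined near $\{w\}\times\PP^1$ and are holomorphic except
for a pole of order at most $k$ along $z=\infty$. Their images under
$\iota_L$ are polynomials in $z$ of degree at most $k$. By \eqref{criterion}
and \eqref{onto}, these polynomials are restrictions of germs of $\cM_k$ at
$w$. By Cartan's Theorem A, those germs are $\cO$--linear combinations of
elements of $H^0(V,\cM_k)$. So the sections of $\iota^{-1}\cG$ span the fiber
of $E$ at $x$. By Nakayama's lemma, $\cG=\iota(E)$ near $x$.

Thus the support of the coherent sheaf $\iota(E)/\cG$ on $\Omega'\setminus S$
misses almost every slice. By $(*)$ it has codimension at least two.
Therefore the reflexive sheaf $\cG^{\vee\vee}$ on $\Omega'$ restricts to $E$
on $\Omega'\setminus S$. This proves the proposition, and with it Theorem
\ref{main}.
\end{proof}

\section{Hermitian Yang--Mills--Higgs metrics of finite energy}

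Let $\omega$ be a K\"ahler form on $X$, let $\Lambda_\omega$ be the
contraction with $\omega$, and put $\Delta=\ii\Lambda_\omega\partial\db$ on
functions. Let $S\subset X$ be transparent. Let $(E,\varphi)$ be a Higgs
bundle on $X\setminus S$; thus $\varphi$ is a holomorphic section of
$\mathrm{End}(E)\otimes\Omega^1_X$ with $\varphi\wedge\varphi=0$. The
hermitian Yang--Mills--Higgs equation for a metric $h$ on $E$ is
\begin{equation}\label{hymh}
\ii\Lambda_\omega(F+[\varphi,\varphi^*])=\lambda\cdot\Id_E\, ,
\end{equation}
where $\lambda$ is a real constant. For $\varphi=0$ it is the
Hermite--Einstein equation.

\begin{theorem}\label{reg}
Let $h$ be a solution of \eqref{hymh} on $X\setminus S$ of finite energy.
Then $(E,\varphi)$ extends to a reflexive Higgs sheaf $(\cE,\varphi)$ on $X$.
The functions $|\varphi|$ and $|\Lambda_\omega F|$ are locally bounded on
$X$. The metric $h$ extends to a smooth solution of \eqref{hymh} on the locus
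where $\cE$ is locally free, which is the complement of an analytic set of
codimension at least three.
\end{theorem}

The proof uses the following lemma, whose slicing argument follows \cite{BS}.

\begin{lemma}\label{bounded}
Let $E'$ be a hermitian holomorphic vector bundle of finite energy on
$X\setminus S$, with curvature $F'$. Let $U\subset X$ be open, and let
$\sigma$ be a holomorphic section of $E'$ on $U\setminus S$. Then
$u=\log(1+|\sigma|^2)$ belongs to $W^{1,2}_{\mathrm{loc}}(U)$. If moreover
$\langle\ii\Lambda_\omega F'\sigma,\sigma\rangle\leq C|\sigma|^2$, then
$|\sigma|$ is locally bounded on $U$.
\end{lemma}

\begin{proof}
The usual curvature inequality for the section $(1,\sigma)$ of $\cO\oplus E'$
gives
\begin{equation}\label{lelong}
\ii\partial\db u\geq-\frac{\langle\ii F'\sigma,\sigma\rangle}{1+|\sigma|^2}
\qquad\text{on }U\setminus S\, .
\end{equation}
Take coordinates as in Lemma \ref{box}. Let $\eta(z)$ be a cutoff function
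with compact support in $|z|<R$ that equals $1$ for $|z|\leq1$. Then $u$ is
bounded on the support of $d\eta$, uniformly in $w$. For $w\notin N$ we
multiply \eqref{lelong} by $\eta^2u$ and integrate by parts over the disc
above $w$. With $L^2$ norms on this disc, we find
$$
\|d_z(\eta u)\|^2\leq C\|F'\|\,\|\eta u\|+C\, .
$$
The Poincar\'e inequality gives $\|\eta u\|^2+\|d_z(\eta u)\|^2\leq
C(1+\|F'\|^2)$. Integrating over $w$, we see that $u$ and its derivatives
along $\CC e_n$ are square integrable near $x_0$, on the complement of $S$.
We can choose $n$ linearly independent vectors $e_n$. So $u$ and $du$ are
square integrable there.

For a test function $\zeta$, apply Lemma \ref{cap} to
$K=S\cap\mathrm{supp}\,\zeta$. The functions $(1-\psi_k)\zeta$ vanish near
$S$ and tend to $\zeta$ in $W^{1,2}$. It follows that $u\in
W^{1,2}_{\mathrm{loc}}(U)$. Under the additional hypothesis, it also follows
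that the inequality $\Delta u\geq-C$, given by \eqref{lelong}, holds weakly
on all of $U$. Weak subsolutions are locally bounded above \cite[Theorem
8.17]{GT}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
The sheaf $\cE$ is given by Theorem \ref{main}. Being reflexive, it is
locally free outside an analytic set of codimension at least three. The Higgs
field extends by Lemma \ref{hartogs}.

We bound $\varphi$ by Simpson's computation \cite{Sim}. In a unitary coframe
we have $\ii\Lambda_\omega F=\lambda\cdot\Id_E-\Theta$, where
$\Theta=\sum_j[\varphi_j,\varphi_j^*]$, and
$$
\sum_j\langle[\Theta,\varphi_j],\varphi_j\rangle=|\Theta|^2\geq0\, .
$$
So the section $\varphi$ of $E'=\mathrm{End}(E)\otimes\Omega^1_X$ locally
satisfies the hypothesis of Lemma \ref{bounded}, with a constant that depends
only on the Ricci curvature of $\omega$. Hence $|\varphi|$ is locally
bounded. By \eqref{hymh}, so is $|\Lambda_\omega F|$. The lemma now applies
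to all local holomorphic sections $\sigma$ of $E$ and of its dual. For these,
$|\sigma|^2$ is locally bounded and of class $W^{1,2}_{\mathrm{loc}}$. It
satisfies $\Delta|\sigma|^2\geq-C$ locally outside $S$, and by Lemma
\ref{cap} this holds weakly across $S$.

Let $H$ be the matrix of $h$ in a local frame of $\cE$. By the above, $H$ and
$H^{-1}$ are locally bounded, and $H\in W^{1,2}_{\mathrm{loc}}$. We claim
that $H$ has a limit at each point $x\in S$ in the domain of the frame.

Let $f$ be a bounded weak solution of $\Delta f\geq-C$, and let $M(t)$ be its
essential supremum on the ball $B_t(x)$. The weak Harnack inequality
\cite[Theorem 8.18]{GT} bounds the mean of $M(4t)-f$ over $B_{2t}(x)$ by
$C(M(4t)-M(t)+t^2)$. So $f$ converges in the mean at $x$ to $\lim_{t\to
0}M(t)$. Applying this to the functions $|\sigma|^2$ and polarizing, we see
that $H$ converges in the mean at $x$ to a positive definite matrix $H_x$.
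The function
$$
f=\tr(H_x^{-1}H)+\tr(H_xH^{-1})-2r
$$
is, up to a constant, a sum of squared norms of holomorphic sections of $E$
and of its dual. It converges in the mean to zero at $x$, and hence
$M(t)\to0$. Since $f\geq C^{-1}|H-H_x|^2$, the claim follows. Thus $H$
extends continuously.

Outside $S$, equation \eqref{hymh} has the form
$$
\Delta H=\Gamma(x,H,dH),\qquad|\Gamma(x,H,dH)|\leq C(1+|dH|^2)\, ,
$$
where $\Gamma$ is smooth in all its arguments. The right hand side is
locally integrable. Testing with $(1-\psi_k)\zeta$ and using dominated
convergence, we see that the equation holds weakly across $S$. A continuous
weak solution in $W^{1,2}$ of such a system has H\"older continuous first
derivatives \cite{GG}; compare \cite[Proposition 1]{BS}. The Schauder
estimates then show that $H$ is smooth.
\end{proof}

\begin{corollary}
Let $(X,\omega)$ be a compact connected K\"ahler manifold, and let $S\subset
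X$ be a transparent closed subset, for example one with $\cH^{2n-2}(S)=0$. A
Higgs bundle on $X\setminus S$ admits a solution of \eqref{hymh} of finite
energy if and only if it is the restriction of a polystable reflexive Higgs
sheaf on $X$.
\end{corollary}

\begin{proof}
A smooth metric on the locally free locus of a torsionfree sheaf is called
admissible if $F$ is square integrable and $\Lambda_\omega F$ is bounded.
Biswas and Schumacher proved that a torsionfree Higgs sheaf on $X$ carries an
admissible solution of \eqref{hymh} if and only if it is polystable
\cite[Corollary 3.5]{BiS}; the case $\varphi=0$ is in \cite{BS}. By Theorem
\ref{reg}, a solution of finite energy on $X\setminus S$ extends to an
admissible solution on $(\cE,\varphi)$. Conversely, an admissible solution
restricts to a solution of finite energy on $X\setminus S$.
\end{proof}

\end{document}
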